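# Fully polynomial optimal multiple stopping, with exponents independent of the number of rights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study optimal stopping with $k$ exercise rights, $T$ dates and bounded rewards, for an arbitrary path-dependent information process that is available through a conditional simulator. For one right, Chen and Goldberg gave an algorithm with error $\epsilon$ and cost $\exp(O(\epsilon^{-2}))\,T^{O(1/\epsilon)}$. We prove that the $k$-right problem can be solved, for both the value and a policy, at cost $2^{O(k)}(T/\epsilon)^p$, where $p$ is an absolute constant. The problem is thus fixed-parameter tractable in $k$, and fully polynomial whenever $k=O(\log(T/\epsilon))$. No smoothness, discounting or Markov assumption is used. Under an additional margin condition, we also construct an unbiased estimator of the value whose variance and expected cost are polynomial in $T$. Our main tool is a compression theorem, which uses crude estimates of the value function to discard almost all exercise dates at a loss far smaller than the error of those estimates.

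## 1. Introduction

### 1.1. Overview of problem

In multiple stopping, a decision maker watches a stochastic process and may collect the current reward on at most $k$ of $T$ dates. Examples include swing options and the sale of $k$ units to correlated buyers. The case $k=1$ is classical optimal stopping. When rewards depend on a high-dimensional history, dynamic programming is unavailable and nested simulation costs exponentially much in $T$.

Chen and Goldberg (2026) showed that for $k=1$ and fixed accuracy, a simulator suffices for a polynomial-time algorithm. The degree of their polynomial grows like $1/\epsilon$. They ask for faster methods, and name multiple stopping as a direction for generalization.

Multiple stopping adds a second difficulty. It is a nest of $k$ single stopping problems, each supplying the rewards of the next. Even a fully polynomial method for one right would, if iterated, give a polynomial whose degree grows with $k$. We show that the degree need depend on neither $\epsilon$ nor $k$.

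### 1.2. Main contributions

**1.2.1. One exponent for every number of rights.** We compute an $\epsilon$-approximate value and an $\epsilon$-optimal policy with $2^{O(k)}(T/\epsilon)^p$ simulator calls and arithmetic operations (Theorems 2 and 3). The dimension enters only through the cost of simulating the process and evaluating rewards. A relative-error version covers unbounded rewards (Corollary 1).

**1.2.2. Compression of exercise dates.** Consider the stopping problem that defines the marginal value of the $j$-th right, and suppose it has $H$ dates. We replace it by a problem with $H^{0.9}$ dates, losing $O(H^{-0.01})$ in value. The construction needs that marginal value only to within $H^{0.01}$, and needs accurate values only for a problem with about $H^{0.01}$ fewer rights (Theorem 1).

**1.2.3. Unbiased estimation.** Under a margin condition we attain the Monte Carlo rate $\epsilon^{-2}$, without bias and with polynomial dependence on $T$ (Theorem 4).

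### 1.3. Limitations of our methodology and additional literature review

**1.3.1. Limitations.** Our constants, including $p$, are astronomically large, so the results concern complexity and not numerical practice. We do not obtain polynomial dependence on $k$, and we have no lower bound that excludes it.

**1.3.2. Additional literature review.** Besides Chen and Goldberg (2026), the closest results known to us are the following.

- Chen (2021) contains preliminary extensions of their approach to multiple stopping.
- Cetin, Chen and Goldberg (2025) treat online packing under general correlations, with error $\epsilon T$ for fixed $\epsilon$.
- AmaniHamedani et al. (2026) obtain relative error for one right without moment assumptions, using stronger oracles. Their exponent also grows like $1/\epsilon$.
- Zhou et al. (2023) give an unbiased estimator for one right under a margin condition, with variance and cost bounds $O(10^{T^2})$.

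We use several classical ideas. The recursion for marginal values goes back to Derman, Lieberman and Ross (1972); see also Meinshausen and Hambly (2004). Subtracting a simulated martingale is standard in the dual approach (Rogers 2002, Haugh and Kogan 2004, Andersen and Broadie 2004). Stopping only at randomly offered dates was studied by Dupuis and Wang (2002). Our last step is the random tree of Broadie and Glasserman (1997).

The balance between many crude calls and few accurate ones is that of multilevel Monte Carlo (Giles 2008) and its recursive forms (Beck et al. 2020, 2023). The bounds for those recursive methods depend on Lipschitz constants or on a discount factor.

### 1.4. Organization

Section 2 formulates the problem, and Section 3 presents the compression theorem. Section 4 gives the algorithms and their guarantees. Section 5 treats unbiased estimation, and Section 6 concludes. Appendices A–C contain the longer proofs.

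## 2. Problem Formulation

### 2.1. Formulation of problem and notation

Let $Y_1,\dots,Y_T$ be the information process. A *history* $x$ is a partial trajectory $(Y_1,\dots,Y_t)$, and $Z(x)$ is the reward for exercising at $x$. For $1\le k\le T$, let $\mathrm{OPT}_k$ be the largest expected total reward of an adapted policy that exercises on at most $k$ dates. We append a date $T+1$ with reward zero.

Let $U(x,j)$ be the optimal expected reward from the dates strictly after $x$, with $j$ rights left. Put $V(x,0)=0$ and $V(x,j)=\max\{U(x,j),\,Z(x)+U(x,j-1)\}$. The *marginal values* are
$$c(x,j)=U(x,j)-U(x,j-1),\qquad m(x,j)=V(x,j)-V(x,j-1).$$
We set $c(x,j)=+\infty$ for $j\le0$. Note that $\mathrm{OPT}_k=\sum_{j=1}^k c(\emptyset,j)$.

**Lemma 1.** *For $j\ge1$, both $c(x,j)$ and $m(x,j)$ lie in $[0,1]$ and are nonincreasing in $j$, provided that all rewards lie in $[0,1]$. If $x'$ denotes the next history, then*
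$$c(x,j)=\mathbb E[m(x',j)\mid x],\qquad m(x,j)=\max\big\{c(x,j),\ \min\{Z(x),c(x,j-1)\}\big\}.\tag{1}$$

*Proof.* The first identity is the dynamic programming principle. Since $V(x,j)=U(x,j)+(Z(x)-c(x,j))^+$,
$$m(x,j)=c(x,j)+(Z(x)-c(x,j))^+-(Z(x)-c(x,j-1))^+.$$
If $c(x,\cdot)$ is nonincreasing, this is the second identity. Both identities preserve the bounds and the monotonicity, so backward induction finishes the proof. ∎

### 2.2. Assumptions

**Assumption 1.** All rewards lie in $[0,1]$.

**Assumption 2.** Given any history, an independent continuation can be sampled in time $C$. A reward can be evaluated in time $G$.

As in Chen and Goldberg (2026), we compute with real numbers and ignore storage costs. Each arithmetic operation, comparison, rounding or uniform random draw costs one unit. Throughout, $O(\cdot)$ hides only absolute constants. We repeatedly use the median trick: the median of $O(\log(2/\beta))$ independent runs reduces a failure probability from $1/4$ to $\beta$.

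## 3. Theory

### 3.1. Simple intuition

By (1), $m(\cdot,j)$ is the value of a single stopping problem with reward $\min\{Z,c(\cdot,j-1)\}$. Round the rewards to a grid. A date is nearly useless if enough equally good dates are very likely to follow it. On any path, only the last few visits to each grid level lack such successors. We can therefore discard most dates, keeping a number that depends on the size of the grid and not on the horizon.

At high accuracy the grid is too large for this to help. However, subtracting a martingale does not change a stopping problem, and a crude estimate of $m(\cdot,j)$ yields a martingale that greatly narrows the relevant range of rewards. A narrower range leaves fewer dates. With fewer dates, we can afford a better estimate, which narrows the range again.

After repeating this, only a constant number of dates remain. Only there do we make expensive recursive calls.

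### 3.2. Skeletons

Fix a history $x_0$ of length at most $T$, an index $j\ge1$ and an accuracy $\delta\in(0,1)$. Multiply all rewards by $4/\delta$, so that the goal is to estimate $c(x_0,j)$ to within $4$.

A *skeleton* is a Markov chain $S_0,S_1,\dots$ with kernel $P$. It starts at a fixed nonterminal root and ends at its first *terminal* state. States may record their whole past. Each state $s$ carries:

- a history $x(s)$;
- a *cap* $z(s)\le Z(x(s))$;
- a number $\widehat M(s)$.

The root has history $x_0$ and cap $-\infty$. We write $c(s,i)=c(x(s),i)$ and $m(s,i)=m(x(s),i)$, except that at the root we set $m(s,i)=c(x_0,i)$. We require that
$$c(s,i)\ge \big(Pm(\cdot,i)\big)(s)\quad\text{for all nonterminal }s\text{ and all } i\ge1.\tag{2}$$

Each $m(\cdot,i)$ is then a supermartingale, and $c(s,i)\ge\mathbb E[m(S_\nu,i)\mid s]$ for every strictly later stopping time $\nu$. Hence (2) is preserved when we attach freshly randomized labels to states, observe the chain along increasing stopping times, or end it at a stopping time.

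Write $m(s)=m(s,j)$ and $b(s)=\min\{z(s),c(s,j-1)\}$. For $d\in\{0,16\}$ define
$$w_d(s)=\begin{cases}\max\{b(s),\,m(s)-d\},&s\text{ terminal},\\ \max\{b(s),\,Pw_d(s)\},&\text{otherwise.}\end{cases}$$
The function $w_{16}$ measures the effect of knowing the terminal values only roughly. Since $b\le m$ and $Pm\le m$,
$$w_0-16\le w_{16}\le w_0\le m.\tag{3}$$

A skeleton has **size** $H$ if it makes at most $H$ steps and there is a martingale $M$ such that, at every state,
$$|m-M|\le H\qquad\text{and}\qquad|\widehat M-M|\le H^{-30}.$$
It has **error** $e$ if $w_0\ge m-e$ at every state and $w_{16}\ge m-e$ at the root.

The original process is itself a skeleton: take caps $Z$, $M=\widehat M=0$, and termination at date $T+1$. It has size $\max\{T+1,4/\delta\}$ and, by (1), error zero.

### 3.3. Approximation guarantees when compressing a skeleton

**Theorem 1 (Compression).** *There is an absolute constant $K_*$ with the following property. Let $K\ge K_*$, $H=K^{100}$ and $r=\lceil K\rceil$. Take a skeleton of size $H$ and error $e\le1$. Suppose that at any state $s$ we can obtain, using fresh randomness:*

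- *(a) a label $u(s)$ with $|u(s)-m(s)|\le K$;*
- *(b) a label $v(s)$ with $c(s,j-r)-1/K\le v(s)\le c(s,j-r)$, where $v=+\infty$ if $j\le r$;*
- *(c) estimates to within $3H^{-30}$ of conditional expectations $\mathbb E[u(S_\nu)\mid s]$ at stopping times $\nu$.*

*Then the construction in Appendix A gives a skeleton of size $H^{0.9}$ and error $e+5/K$.*

The loss is of order $1/K$ although the estimate (a) has error $K$. Estimate (a) is cheap because it is crude, and (b) is cheap because it involves $r$ fewer rights. Estimate (c) is an ordinary sample mean.

## 4. Polynomial-time Algorithms and their Analysis

### 4.1. High-level description of algorithms

**Algorithm $\mathcal E(x_0,j,\delta)$, estimating $c(x_0,j)$.**

1. If $j\le0$, return $+\infty$. Otherwise, if $\delta\ge1$ or no dates remain, return $0$.
2. Rescale, and start from the original process as a skeleton.
3. Apply Theorem 1 until the size is below $K_*^{100}$. Obtain the labels from recursive calls to $\mathcal E$.
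4. Evaluate the last skeleton by nested simulation, with $\widehat M$ as a control variate. Here call $\mathcal E$ with index $j$ at accuracy $2\delta$, and with index $j-1$ at accuracy $\delta/4$.

No skeleton is stored. Each is a simulator that calls the simulator of the previous one.

### 4.2. Algorithmic analysis and complexity guarantees

Appendix B proves the following.

**Lemma 2.** *Under Assumptions 1 and 2, there are absolute constants $\Lambda_0,p_0$ such that $\mathcal E(x,j,\delta)$ is within $\delta$ of $c(x,j)$ with probability at least $3/4$, for all $j\ge1$ and $\delta\in(0,1)$. Its running time is always at most $(C+G+1)\Lambda_0^j(T/\delta)^{p_0}$.*

**Theorem 2 (Optimal value approximation).** *There are absolute constants $\Lambda,p$ such that, under Assumptions 1 and 2 and for all $\epsilon,\beta\in(0,1)$, one can compute $X$ with $\mathbb P(|X-\mathrm{OPT}_k|\le\epsilon)\ge1-\beta$ in time*
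$$(C+G+1)\,\Lambda^k\,(T/\epsilon)^p\,\log(2/\beta).$$

**Theorem 3 (Optimal policy).** *Under the same assumptions, there is a randomized policy with expected reward at least $\mathrm{OPT}_k-\epsilon$. Each of its decisions takes time at most $(C+G+1)\Lambda^k(T/\epsilon)^p$.*

**Corollary 1 (Unbounded rewards).** *Replace Assumption 1 by the following: rewards are nonnegative, and their pathwise maximum $Z^*$ satisfies $0<\mathbb E[(Z^*)^2]\le\gamma(\mathbb EZ^*)^2<\infty$ for a known $\gamma$. Then $\mathrm{OPT}_k$ can be estimated to relative error $\epsilon$, with probability at least $1-\beta$, in time $(C+G+1)2^{O(k)}(T\gamma/\epsilon)^{O(1)}\log(2/\beta)$.*

### 4.3. Proofs of the algorithmic results from Lemma 2

*Proof of Theorem 2.* Estimate each $c(\emptyset,j)$, $j\le k$, to within $\epsilon/k$ with failure probability $\beta/k$, and add the estimates. ∎

*Proof of Theorem 3.* Put $\Delta(x,j)=Z(x)-c(x,j)$. Call an action *wrong* if it exercises when $\Delta<0$ or waits when $\Delta>0$. Let $U^\pi$ be the analogue of $U$ for a policy $\pi$. Telescoping the dynamic programming equation gives
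$$U(x,j)-U^\pi(x,j)=\mathbb E^\pi\sum_t|\Delta_t|\,\mathbf 1\{\text{wrong action at }t\},\tag{4}$$
where the sum runs over the later dates at which a right remains.

At each date, estimate $c$ to within $\epsilon/(2T)$ with failure probability $\epsilon/(2T)$. Exercise if $Z$ exceeds the estimate. Since $|\Delta|\le1$, each date contributes at most $\epsilon/T$ to (4). ∎

*Proof of Corollary 1.* Let $\mu=\mathbb EZ^*$. As Chen and Goldberg observe, stopping at the first reward above $\mu/3$ and applying the Paley–Zygmund inequality gives $\mathrm{OPT}_1\ge4\mu/(27\gamma)$. The same bound holds for $\mathrm{OPT}_k$.

Using $O(\gamma\log(2/\beta))$ trajectories, find $\hat\mu$ that lies in $[\mu/2,3\mu/2]$ with probability at least $1-\beta/2$. Truncate the rewards at $\bar Z=30k\gamma^2\hat\mu/\epsilon$. This loses at most $k\gamma\mu^2/\bar Z\le\epsilon\,\mathrm{OPT}_k/2$. Divide the rewards by $\bar Z$ and apply Theorem 2 with accuracy $\epsilon^2/(700k\gamma^3)$ and failure probability $\beta/2$. After scaling back, the additional error is at most $\epsilon\,\mathrm{OPT}_k/2$. ∎

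## 5. Unbiased Estimation under a Margin Condition

When near ties are uncommon, Lemma 2 is needed at only one accuracy, which does not depend on $\epsilon$.

**Assumption 3.** There are known $\alpha\in(0,1]$ and $\Gamma\ge1$ such that, for every history $x$ of length less than $T$, every $1\le j\le k$ and every $h>0$, the next history $x'$ satisfies
$$\mathbb P\big(Z(x')>0,\ |\Delta(x',j)|\le h\ \big|\ x\big)\le\Gamma h^\alpha.$$

**Theorem 4.** *Under Assumptions 1–3, one can sample $W$ with $\mathbb EW=\mathrm{OPT}_k$ and $\operatorname{Var}W\le2k^2$ in expected time*
$$(C+G+1)\,2^{O(k)}\,(2T\Gamma/\alpha)^{O(1/\alpha)}.$$

Averaging $\lceil 2k^2\epsilon^{-2}\rceil$ copies gives root mean square error at most $\epsilon$. The comparison with Zhou et al. (2023) needs one qualification: they allow unbounded rewards and state their margin condition unconditionally, whereas ours is conditional on the preceding history. The proof is in Appendix C.

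## 6. Conclusion

With a conditional simulator, multiple stopping can be solved in time polynomial in the horizon and the inverse accuracy, with a degree that does not depend on the number of rights. Two questions remain.

**Dependence on the number of rights.** Our recursion loses a constant factor for each right. Can $2^{O(k)}$ be replaced by a polynomial?

**Size of the exponent.** Most of $p$ comes from solving the last skeleton by brute force. A better final step, and a sharper compression theorem, would be needed for a practical method.

## Appendix A. Proof of Theorem 1

Set
$$\eta=1/K,\quad L=\lceil H^{1/3}\rceil,\quad \rho=K^{40},\quad R=2\rho,\quad \theta=H^{-27},\quad J=\lceil 2R/\eta\rceil.$$
All inequalities between these quantities are asserted for sufficiently large $K$.

Attach the labels $u,v$ to each state. The root's labels are drawn once and then held fixed. Any further estimate made at a state also becomes part of that state. Let $\mathcal G_n$ be the resulting filtration. Labels do not change $w_0$ or $w_{16}$.

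To *cut* a skeleton at a stopping time is to declare the state reached there terminal. For a given skeleton, let $\tau$ be the first step at which $w_{16}=b$ or the state is terminal. Then $w_{16}(S_{n\wedge\tau})$ is a martingale.

**Lemma 3.** *Cutting at a stopping time $\nu\ge1$ does not decrease $w_0$ at any remaining state. It decreases $w_{16}$ at the root by at most $16\,\mathbb P(\nu<\tau)$.*

*Proof.* At a new terminal state, $w_0$ becomes $m$, which is at least its old value. Backward induction gives the first claim.

For the second claim, stop at $\tau\wedge\nu$. If $\tau\le\nu$, the payoff is at least the old $w_{16}(S_\tau)$. Otherwise it is at least $m(S_\nu)-16\ge w_{16}(S_\nu)-16$. Now take expectations. ∎

### A.1. Narrowing the range

In this subsection, $w=w_{16}$ and $\tau$ refer to the given skeleton. By (3) and $e\le1$, we have $m-17\le w\le m$. Hence $|u-w|\le2K$.

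**First cut.** At each nonterminal state other than the root, estimate $Pu(s)$ using (c). Cut if $u(s)$ exceeds this estimate by more than $5K$.

At such a state, $w-Pw>5K-1-4K>0$, so $w=b$. Thus the new terminal step $\sigma$ satisfies $\sigma\ge\tau$.

At every remaining nonterminal state,
$$|u-Pu|\le6K.\tag{5}$$
The lower bound on $u-Pu$ follows from $m\ge Pm$. The upper bound follows from the cutting rule, or from $w=Pw$ at the root.

**A new martingale.** Put $u_n=u(S_{n\wedge\sigma})$ and $t_i=iL$. Define $M'_0=u_0$ and
$$M'_{n+1}-M'_n=\mathbb E[u_{t_{i+1}}\mid\mathcal G_{n+1}]-\mathbb E[u_{t_{i+1}}\mid\mathcal G_n],\qquad t_i\le n<t_{i+1}.$$
Define $\widehat M'$ by the same formula with the estimates (c). Then $|\widehat M'-M'|\le6H^{-29}\le\theta$. By (5),
$$\big|u_n-\mathbb E[u_{t_{i+1}}\mid\mathcal G_n]\big|\le6KL,\qquad t_i\le n\le t_{i+1}.\tag{6}$$
In particular, $u-M'$ changes by at most $12KL$ in one step.

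**Second cut.** Cut at the first step $\nu$ at which $|u-\widehat M'|>\rho$. At every remaining state, including the terminal one, $|u-M'|\le\rho+\theta+12KL$. Therefore
$$|m-M'|\le R-17.\tag{7}$$

**Lemma 4.** $\mathbb P(\nu<\tau)=O(K^{-11})$.

*Proof.* The process $X_n=w(S_{n\wedge\tau})-M'_{n\wedge\tau}$ is a martingale with $|X_0|\le2K$. Its increment from $t_i$ to $t_{i+1}$ equals $\xi_i-\mathbb E[\xi_i\mid\mathcal G_{t_i}]$, where
$$\xi_i=\mathbf 1\{\tau>t_i\}\Big(w(S_{t_{i+1}\wedge\tau})-\mathbb E[u_{t_{i+1}}\mid\mathcal G_{t_{i+1}\wedge\tau}]\Big).$$
By (6) and $\tau\le\sigma$,
$$|\xi_i|\le2K+6KL\,\mathbf 1\{t_i<\tau<t_{i+1}\}.$$
At most one of these indicators is nonzero, and there are at most $H/L+1$ blocks. Orthogonality of martingale increments gives
$$\mathbb EX_\tau^2\le4K^2+8K^2(H/L+1)+72K^2L^2=O(K^2H^{2/3}).$$
On $\{\nu<\tau\}$ we have $|X_\nu|\ge\rho-\theta-2K\ge\rho/2$. Doob's maximal inequality bounds the probability of this event by $O(K^2H^{2/3}/\rho^2)=O(K^{-11})$. ∎

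Apply Lemma 3 at the time $\sigma\wedge\nu$. The two cuts together add $O(K^{-11})$ to the error.

### A.2. Rounding, and the gain from a single date

At each nonterminal state other than the root, define the *level* and the new cap by
$$\ell(s)=\eta\left\lfloor\frac{\min\{z(s),\,v(s),\,\widehat M'(s)+R\}-\widehat M'(s)}{\eta}\right\rfloor,\qquad z'(s)=\widehat M'(s)+\ell(s).$$
Other states keep their caps and have no level. Let $b'=\min\{z',c(\cdot,j-1)\}$, and let $w'_d$ be the corresponding values.

We have $b\le z$ and $b\le c(\cdot,j-r)\le v+\eta$. By (7), also $b\le m\le\widehat M'+R$. Hence $b-2\eta\le b'\le b$, and rounding adds at most $2\eta$ to the error.

Call $s$ *active* if $\ell(s)\ge-R$. For active $s$, let $f(s)$ be the probability, starting from $s$, that fewer than $r$ later states have level at least $\ell(s)$.

**Lemma 5.** *Let $d\in\{0,16\}$ and let $s$ be nonterminal. If $s$ is active, then*
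$$b'(s)-Pw'_d(s)\le2Rf(s)+2\theta.$$
*Otherwise $b'(s)\le Pw'_d(s)$.*

*Proof.* By (7), every terminal payoff is at least $M'-R+1$. So $Pw'_d\ge M'-R+1$, which proves the claim for states that are not active.

Fix an active $s$ and put $\lambda=\ell(s)-\theta\le R$. Call a state *high* if its level is at least $\ell(s)$. Let $f_i(s')$ be the probability, starting from $s'$, of fewer than $i$ later high states. At a high state $s'$, the definition of $z'$ gives
$$\min\{Z(x(s')),\,c(s',j-r)\}\ge z'(s')\ge M'(s')+\lambda.\tag{8}$$
We claim that, at every high state,
$$c(s',j-r+i)\ge M'(s')+\lambda-2Rf_i(s'),\qquad 0\le i\le r-1.\tag{9}$$

For $i=0$ this is (8). Let $i\ge1$ and $q=j-r+i$. If $q\le0$, the left side is $+\infty$. Otherwise, let $s''$ be the first state after $s'$ that is high or terminal.

- If $s''$ is high, then (1), (8) and the induction hypothesis give
$$m(s'',q)\ge\min\{Z(x(s'')),c(s'',q-1)\}\ge M'(s'')+\lambda-2Rf_{i-1}(s'').$$
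- If $s''$ is terminal, then $q\le j$ and (7) give
$$m(s'',q)\ge m(s'',j)\ge M'(s'')+\lambda-2R.$$

Take expectations, using (2) and optional sampling for $M'$. Since
$$f_i(s')=\mathbb P(s''\text{ terminal})+\mathbb E\big[f_{i-1}(s'');\ s''\text{ high}\big],$$
we obtain (9).

Finally, continue from $s$ to the next high or terminal state and stop there. At a high state, (8) and the case $i=r-1$ of (9) give $b'\ge M'+\lambda-2Rf_{r-1}$. At a terminal state, the payoff is at least $M'+\lambda-2R$. Therefore
$$Pw'_d(s)\ge M'(s)+\lambda-2Rf(s).$$
Since $b'(s)\le z'(s)\le M'(s)+\lambda+2\theta$, the lemma follows. ∎

### A.3. Discarding dates

At each active state $s$, simulate $J$ independent continuations of the chain of A.2. *Keep* $s$ if at least one of them contains fewer than $r$ later states of level at least $\ell(s)$. Always keep the root and the terminal state. The *thinned* skeleton is the chain observed at its kept states, with caps $z'$ and numbers $\widehat M'$.

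An active state is kept with probability $\kappa=1-(1-f)^J$. Since $(1-f)^J\le(1+Jf)^{-1}$ and $J\ge2R/\eta$,
$$\kappa\le Jf,\qquad(1-\kappa)(2Rf+\eta)\le\eta.\tag{10}$$

**Lemma 6.** *Thinning lowers each $w'_d$ by at most $\eta+2\theta H$ at every kept state. The expected number of kept states is $O(K^{83})$.*

*Proof.* Let $y(s)$ be the value of the thinned problem at $s$, before it is revealed whether $s$ is kept. Then $y=w'_d$ at terminal states. At other states,
$$y=\kappa\max\{b',Py\}+(1-\kappa)Py,$$
where we put $\kappa=0$ if the state is not active. The value at a kept state is at least $y$.

We show by backward induction that $y\ge w'_d-e_n$ at step $n$, where $e_n=\eta+2\theta(H-n)$. If $b'\le Pw'_d$, this follows from $y\ge Py$. Otherwise the state is active and $w'_d=b'$. Lemma 5 and (10) then give
$$y\ge b'-(1-\kappa)\big(b'-Pw'_d+e_{n+1}\big)\ge b'-(1-\kappa)\big(2Rf+2\theta+e_{n+1}\big)\ge b'-e_n.$$

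For the count, note that active states have at most $2R/\eta+1$ possible levels. On any path, among the states of a given level, only the last $r$ can have fewer than $r$ successors of at least that level. By the tower property,
$$\mathbb E\sum_{n:\,S_n\text{ active}}f(S_n)\le r(2R/\eta+1).$$
By (10), the expected number of kept states is at most $2+Jr(2R/\eta+1)=O(K^{83})$. ∎

**Third cut.** Cut the thinned skeleton at its step $\lfloor K^{90}\rfloor$. By Markov's inequality and Lemma 3, this adds $O(K^{-7})$ to the error.

The resulting skeleton makes at most $H^{0.9}$ steps. The process $M'$ is still a martingale, by optional sampling. Also $|m-M'|\le R\le H^{0.9}$ and $|\widehat M'-M'|\le\theta=(H^{0.9})^{-30}$. So the size is $H^{0.9}$. The error has grown by at most
$$O(K^{-11})+3\eta+2\theta H+O(K^{-7})\le5/K.$$
This proves Theorem 1. ∎

## Appendix B. Formal description of the algorithm and proof of Lemma 2

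Take $K_*$ sufficiently large and put $H_*=K_*^{100}$. Define
$$H_0=\max\{T+1,\,4/\delta,\,H_*\},\qquad H_{i+1}=H_i^{0.9},\qquad K_i=H_i^{1/100}.$$
Let $I$ be the first index with $H_I<H_*$. For $i<I$, *round $i$* applies Theorem 1 with $K=K_i$ to turn skeleton $i$ into skeleton $i+1$. Since $K_i\ge2K_{i+1}$, every error is at most $\sum_{i<I}5/K_i\le10/K_*\le1$.

### B.1. Supplying the estimates

Consider a round with parameters $K$ and $H$. Accuracies of recursive calls are given in the original units.

- **Label $u$.** Call $\mathcal E$ with indices $j$ and $j-1$ at accuracy $K\delta/4$, and apply (1). At the root, use the first call alone.
- **Label $v$.** Call $\mathcal E$ with index $j-\lceil K\rceil$ at accuracy $\delta/(8K)$. Rescale and subtract $1/(2K)$.
- **Estimates (c).** Average $\lceil H^{65}\rceil$ independent copies of $u(S_\nu)-\widehat M(S_\nu)+\widehat M(s)$.

The last average has bias at most $2H^{-30}$, and $|u-\widehat M|\le2H$. By Hoeffding's inequality, it misses the tolerance $3H^{-30}$ with probability at most $2e^{-H^3/8}$.

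We now count the transitions of the old skeleton that are used. One transition after the first cut needs $O(H^{65})$ of them. One transition of the chain of A.2 needs $O(LH^{130})$. One transition of the new skeleton needs at most $H(1+JH)$ transitions of the chain of A.2. Allowing for the root, each new transition therefore costs at most $H^{140}$ old ones. Each old transition comes with at most three recursive calls and $O(1)$ further operations.

### B.2. Evaluating the last skeleton

Write $H=H_I$. At each state other than the root, call $\mathcal E$ with index $j-1$ at accuracy $\delta/4$. This gives a label $\tilde b$ with $|\tilde b-b|\le1$. At the root, set $\tilde b=-\infty$.

At a terminal state, also call $\mathcal E$ with index $j$ at accuracy $2\delta$. By (1), this determines $m$ to within $8$. Subtracting $8$ gives a label $\tilde m\in[m-16,m]$.

Let $\tilde w$ be the stopping value of this labelled chain, with reward $\tilde b$ and terminal payoff $\max\{\tilde b,\tilde m\}$. Then $w_{16}-1\le\tilde w\le w_0+1$. Hence $|\tilde w-m|\le2$ at the root, and $|\tilde w-\widehat M|\le2H$ everywhere.

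Sample a tree in which each nonterminal state has $\lceil H^7\rceil$ independent children. At terminal states put $\hat w=\tilde w$. At other states put
$$\hat w(s)=\max\Big\{\tilde b(s),\ \widehat M(s)+\operatorname*{average}_{\text{children }s'}\big(\hat w(s')-\widehat M(s')\big)\Big\}.$$
The tree has at most $e^{H^2}$ nodes, and hence at most $N_*:=e^{H_*^2}$, an absolute constant.

Consider the second argument of this maximum with $\tilde w$ in place of $\hat w$. By Hoeffding's inequality, it is within $1/H$ of $P\tilde w(s)$, except with probability $2e^{-H^3/32}$. With probability at least $19/20$, this holds at every node. In that case, backward induction gives $|\hat w-\tilde w|\le1$ at the root.

The algorithm returns $\delta/4$ times the root value of $\hat w$. On the event above, its error is at most $3\delta/4$.

### B.3. Failure probability

By B.1, the number of transitions of skeleton $i$ that are ever simulated is at most
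$$N_*\prod_{i\le i'<I}H_{i'}^{140}\le N_*H_i^{1400}.$$
This bound holds whether or not the estimates are accurate.

Every recursive call either lowers $j$, or keeps $j$ and at least doubles $\delta$. We may therefore use induction on $j$ and, for fixed $j$, on $\lceil\log_2(1/\delta)\rceil$.

Use the median trick to give each call in round $i$ failure probability at most $(100N_*H_i^{1401})^{-1}$. Give each call in B.2 failure probability at most $(100N_*)^{-1}$.

For the analysis, consider an ideal execution in which any recursive estimate or estimate (c) that misses its tolerance is replaced by the exact value. Theorem 1 and B.2 apply to this execution. The actual execution agrees with it until the first replacement. The probability of any replacement is at most
$$\frac{2}{100}+\sum_{i<I}\Big(\frac{3}{100H_i}+2N_*H_i^{1400}e^{-H_i^3/8}\Big)\le\frac1{10},$$
because $H_i\ge H_*$ for $i<I$. The total failure probability is thus below $1/4$.

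### B.4. Running time

Let $F(j,\delta)$ be the worst-case running time. Charge trivial calls to the caller, so that $F=0$ if $j\le0$ or $\delta\ge1$. With $q=140100$ and an absolute constant $A$, the counts above give
$$\begin{aligned}F(j,\delta)\le{}&A(C+G+1)H_0^{1401}+A\big[F(j,2\delta)+F(j-1,\delta/4)\big]\\&+A\sum_{i<I}K_i^{q}\Big[F\big(j,\tfrac{K_i\delta}4\big)+F\big(j-1,\tfrac{K_i\delta}4\big)+F\big(j-\lceil K_i\rceil,\tfrac{\delta}{8K_i}\big)\Big].\end{aligned}$$

Put $B=4A(C+G+1)\big(4(T+1)H_*\big)^{1401}$. We prove $F(j,\delta)\le B\Lambda_1^j\delta^{-p_0}$ by the same induction, for constants $p_0\ge1401$ and $\Lambda_1\ge1$ chosen below. After substituting the induction hypothesis and dividing by $B\Lambda_1^j\delta^{-p_0}$, the right side is at most
$$\frac14+A\Big[2^{-p_0}+2\sum_{i<I}K_i^q(4/K_i)^{p_0}\Big]+A\Big[\frac{4^{p_0}}{\Lambda_1}+\sum_{i<I}K_i^q(8K_i)^{p_0}\Lambda_1^{-K_i}\Big].$$

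The $K_i$ in these sums are at least $16$, and consecutive ones differ by a factor of at least $2$. First choose $p_0$ so that the middle term is at most $1/4$ for every such sequence. Then choose $\Lambda_1$ so that the last term is at most $1/4$ for every such sequence. This is possible because exponential decay in $K_i$ dominates any fixed power.

Neither choice depends on $j$, $T$ or $\delta$. Absorbing absolute factors into $\Lambda_0$ proves Lemma 2. ∎

## Appendix C. Proof of Theorem 4

We combine policy iteration (see Kolodko and Schoenmakers 2006) with the randomized telescoping of Rhee and Glynn (2015).

Call a randomized policy *$h$-accurate* if it never exercises when $Z=0$ and, whenever $|\Delta|>h$, takes the wrong action with probability at most $h^3$. By (4) and Assumption 3, such a policy satisfies
$$0\le U-U^\pi\le2T\Gamma h^{1+\alpha}.\tag{11}$$

Let $h_n=2^{-n}h_0$, where $h_0^{\alpha/4}=a\alpha^2/(T^3\Gamma)$ and $a>0$ is a small absolute constant. Since $\log(1/h)\le(4/\alpha)h^{-\alpha/4}$,
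$$T^3\Gamma\sum_{n\ge0}h_n^{\alpha/2}\log(1/h_n)=O(a).\tag{12}$$
Moreover, the bound in (11) is at most $h/4$ for all $h\le h_0$.

Lemma 2 supplies an $h_0$-accurate policy $\pi_0$. It can be simulated over the whole horizon in time
$$B_0=(C+G+1)\,2^{O(k)}\,(2T\Gamma/\alpha)^{O(1/\alpha)}.$$
Let $W_0(x,j)\in[0,k]$ be its realized reward after $x$ with $j$ rights.

Let $N$ be an independent random level with $\mathbb P(N=n)=q_n:=h_n^{2+\alpha/2}$ for $n\ge1$, and $N=0$ otherwise. It can be sampled in constant expected time. We construct $h_n$-accurate policies $\pi_n$, and variables $D_n(x,j)$ with mean $U^{\pi_n}(x,j)-U^{\pi_{n-1}}(x,j)$, such that
$$W_n=W_0+\mathbf 1\{1\le N\le n\}\,D_N/q_N$$
has variance at most $2k^2$ and expected cost at most $2B_0$, for every $(x,j)$. All ingredients are sampled independently, and $W_n$ has mean $U^{\pi_n}$.

**The next policy.** Suppose the construction is complete through $n-1$, and write $h=h_n$. Put
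$$\Delta'(x,j)=Z(x)-U^{\pi_{n-1}}(x,j)+U^{\pi_{n-1}}(x,j-1).$$
By (11), $|\Delta'-\Delta|\le h_{n-1}/4=h/2$.

Using $O(k^2h^{-2})$ copies of $W_{n-1}$, form an unbiased estimate $\widehat\Delta$ of $\Delta'$ with variance at most $h^2/16$. The median of $O(\log(1/h))$ such estimates is within $h/2$ of $\Delta'$ with probability at least $1-h^3$. Let $\pi_n$ exercise exactly when $Z>0$ and this median is positive. Then $\pi_n$ is $h$-accurate.

**The next correction.** Simulate $\pi_n$, with exercise indicators $a_t$. At each visited state where a right remains, independently draw an action $a'_t$ of $\pi_{n-1}$ and a fresh estimate $\widehat\Delta_t$. Set
$$D_n=\sum_t(a_t-a'_t)\widehat\Delta_t.$$
Telescoping $U^{\pi_{n-1}}$ along the trajectory shows that $\mathbb ED_n=U^{\pi_n}-U^{\pi_{n-1}}$.

The two actions can differ only when $Z>0$. The event $\{Z>0,\ |\Delta|\le2h\}$ has probability $O(\Gamma h^\alpha)$, and on it $\widehat\Delta$ has conditional second moment $O(h^2)$. When $|\Delta|>2h$, the actions differ with probability at most $9h^3$, and the second moment is $O(1)$. By Cauchy–Schwarz,
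$$\mathbb ED_n^2=O(T^2\Gamma h^{2+\alpha}).$$
The expected cost of $D_n$ is $O\big(Tk^2B_0h^{-2}\log(1/h)\big)$.

**Closing the induction.** Using (12) and $k\le T$,
$$\operatorname{Var}W_n\le k^2+\sum_{i=1}^{n}\frac{\mathbb ED_i^2}{q_i}\le k^2+O(a),$$
and the expected cost of $W_n$ is at most $B_0+O(1)+O(a)B_0$. For small $a$, and $B_0$ larger than an absolute constant, both required bounds hold.

The same bounds hold for $W=W_0+\mathbf 1\{N\ge1\}D_N/q_N$, evaluated at $(\emptyset,k)$. By dominated convergence and (11), its mean is $\lim_nU^{\pi_n}(\emptyset,k)=\mathrm{OPT}_k$. ∎
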